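\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{{\bf R}}
\newcommand{\RN}{\R^n}
\newcommand{\K}{{\bf K}}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\Vc}{{\mathcal V}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\CKO}{C^{k,\omega}(\RN)}
\newcommand{\ve}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bx}{\hfill$\blacksquare$\medskip}
\newcommand{\rbx}{\hfill$\vartriangleleft$}
\newcommand{\rf}[1]{(\ref{#1})}
\newcommand{\SECT}[2]{\section*{\centerline{\normalsize{\bf #1}}}
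\setcounter{section}{#2}\setcounter{theorem}{0}\setcounter{equation}{0}
\addcontentsline{toc}{section}{#1}}
\begin{document}

\centerline{{\bf ON THE SHARP FINITENESS NUMBER FOR SUMS}}
\centerline{{\bf AND TRACES OF SPACES OF SMOOTH FUNCTIONS}}
\vspace*{8mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the norm of a function in the sum of $\CKO$ and a weighted
$L_\infty$-space, and in particular its trace norm on an arbitrary set, is
determined up to a constant by its restrictions to sets of
$$
N(k,n)=\prod_{j=0}^k(k-j+2)^{\binom{n+j-2}{j}}
$$
points, and that no smaller number has this property. This proves
Shvartsman's conjecture on the sharp finiteness number in the Whitney
extension problem for all $k$, $n$ and $\omega$. For $C^{k,1}$-selections of
convex subsets of $\R^d$ the sharp number is $N(k,n)^d$. We also show that an
additive formula for the norm in $L^m_p(\RN)+L_p(\RN;\mu)$, $p>n$, needs terms
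which involve $N(m-1,n)$ points.
\end{abstract}

\tableofcontents

\SECT{1. Introduction.}{1}

By a {\it modulus} we mean a continuous non-decreasing function $\omega$ on
$[0,\infty)$ such that $\omega(0)=0$, $\omega(1)=1$ and $\omega(t)/t$ is
non-increasing. For an integer $k\ge0$, the space $\CKO$ consists of the
functions $F\in C^k(\RN)$ with finite norm
$$
\|F\|_{k,\omega}:=\max_{|\alpha|\le k}\sup_{x}|D^\alpha F(x)|+
\max_{|\alpha|=k}\sup_{x\ne y}
\frac{|D^\alpha F(x)-D^\alpha F(y)|}{\omega(|x-y|)}.
$$
We use the same norm for $\R^d$-valued functions, and we write $C^{k,1}$ when
$\omega(t)=t$. Given a weight $w:\RN\to[0,\infty]$, consider the sum
$\Sigma(w):=\CKO+L_\infty(w)$ with the (semi)norm
$$
\|f\|_{\Sigma(w)}:=\inf\Big\{\|F\|_{k,\omega}+\sup_x w(x)|f(x)-F(x)|:
F\in\CKO\Big\},
$$
where $\infty\cdot0=0$. If $w=\infty$ on a set $E$ and $w=0$ elsewhere, this is
the norm of $f$ in the trace space $\CKO|_E$.

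In \cite{S3} Shvartsman computed the norm in the sum
$L^1_p(\RN)+L_p(\RN;\mu)$, $p>n$, in terms of the {\it two}-point
differences $f(x)-f(y)$. This was a step towards his description \cite{S4} of
the traces of $L^2_p(\R^2)$ by functionals depending on {\it six} points. It is
natural to ask what replaces the numbers two and six for an arbitrary order of
smoothness and an arbitrary dimension. For the spaces $\CKO$ the question takes
the following classical form.

\begin{problem}\label{PR} What is the least number $N$ such that, for all $w$
and $f$, the order of magnitude of $\|f\|_{\Sigma(w)}$ can be found by examining
$f$ on $N$ points at a time?
\end{problem}

The existence of such a {\it finiteness number} is Fefferman's finiteness
principle \cite{F1,F2}. Put
\begin{equation}\label{NKN}
N(k,n):=\prod_{\beta\in{\bf Z}_+^{n-1},\ |\beta|\le k}(k-|\beta|+2)
=\prod_{j=0}^k(k-j+2)^{\binom{n+j-2}{j}},
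\end{equation}
with $N(k,1)=k+2$. Shvartsman \cite{S2} conjectured that \rf{NKN} is the sharp
finiteness number for the traces of $\CKO$. Our main result confirms this.

\begin{theorem}\label{MAIN} Let $k\ge0$, $n\ge1$, and let $\omega$ be a modulus.

(i). For every weight $w$ and every function $f$ on $\RN$,
$$
\|f\|_{\Sigma(w)}\le C(k,n)\,\sup\{\|f\|_{\Sigma(w\one_S)}:
S\subset\RN,\ \#S\le N(k,n)\}.
$$
In particular, a function on a set $E\subset\RN$ has an extension of
$C^{k,\omega}$-norm at most $C(k,n)$ if its restriction to every subset of at
most $N(k,n)$ points has an extension of norm at most $1$.

(ii). For every $A>0$ there is a function on a set of $N(k,n)$ points which has
no extension of norm at most $A$, although its restriction to every proper
subset has an extension of norm at most $1$.
\end{theorem}

\begin{remark}{\em The value $k+2$ for $n=1$ goes back to Whitney \cite{W}. The
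value $3\cdot2^{n-1}$ for $k=1$ is due to Shvartsman \cite{S1} and to Brudnyi
and Shvartsman \cite{BS}. For $k,n\ge2$ the best published bound known to us is
$2^{\dim\Pc_k}$, due to Bierstone and Milman \cite{BM} and to Shvartsman
\cite{S2}. Here $\Pc_k$ is the space of polynomials of degree at most $k$ on
$\RN$. For example, $N(2,3)=288$, whereas that bound gives $1024$. For fixed $n$
the logarithm of $N(k,n)$ has order $k^{n-1}\log k$, while $\dim\Pc_k$ has order
$k^n$.\rbx}
\end{remark}

The second result deals with vector-valued functions and arbitrary convex
constraints. Let $\Gamma(x)\subset\R^d$, $x\in E$, be closed convex sets. A
function $F:\RN\to\R^d$ is a {\it selection of $\Gamma$ on $S\subset E$} if
$F(x)\in\Gamma(x)$ for all $x\in S$.

\begin{theorem}\label{SEL} Let $E\subset\RN$. If $\Gamma$ has a selection of
$C^{k,1}$-norm at most $1$ on every subset of $E$ of at most $N(k,n)^d$ points,
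then it has a selection on $E$ of norm at most $C(k,n,d)$. The number $N(k,n)^d$
cannot be lowered, even if all the sets $\Gamma(x)$ are hyperplanes.
\end{theorem}

The existence of a finiteness number in this problem was proved by Fefferman,
Israel and Luli \cite{FIL}. Jiang, Luli and O'Neill \cite{JLO} reduced it to
$2^{d\dim\Pc_k}$. For $k=0$ the sharp value $2^d$ is due to Fefferman and
Shvartsman \cite{FS}.

Both upper bounds come from one statement about measures. A {\it measure} will
mean a function $\nu:\RN\to\R^d$ with finite support; the points of the support
are its {\it atoms}. We put
$$
\nu(F):=\sum_z\langle\nu(z),F(z)\rangle,\qquad
\|\nu\|_*:=\sup\{\nu(F):\|F\|_{k,\omega}\le1\}.
$$

\begin{theorem}\label{SPLIT} For every modulus $\omega$ and every measure $\nu$
with at most $s$ atoms there are finitely many functions
$c_i:\supp\nu\to[0,1]$ such that
$$
\sum_ic_i=1,\qquad \#\supp c_i\le N(k,n)^d,\qquad
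\sum_i\|c_i\nu\|_*\le C(k,n,d,s)\,\|\nu\|_*.
$$
\end{theorem}

The plan of the proof is as follows. As in \cite{BM,S2}, the known finiteness
principles reduce the problem to sets of bounded cardinality, and such a set is
studied through a tree. In {\bf Section 2} we pass to a limit in which the scales
of the tree are infinitely far apart, and we express $\|\nu\|_*$ by the moments
of $\nu$ over clusters. In {\bf Section 3} we construct measures with $N(k,n)^d$
atoms which cannot be split. This gives the lower bounds.

The bound $2^{\dim\Pc_k}$ uses only the dimension of $\Pc_k$. We also use
multiplication by a generic coordinate $x_1$. It arranges the monomials into
chains of lengths $k-|\beta|+1$, and \rf{NKN} is the product of these lengths,
each increased by one. In {\bf Section 4} we extend this product to an invariant
of an arbitrary subspace of a space with a linear operator. In {\bf Section 5} we
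show that, for a measure which cannot be split, the product attached to a cluster
dominates the {\it sum} of the products attached to its children. This proves
Theorem \ref{SPLIT}. The argument gives no explicit value of the constant $C$.

In {\bf Section 6} we deduce Theorems \ref{MAIN} and \ref{SEL}.
{\bf Section 7} treats the sum $L^m_p(\RN)+L_p(\RN;\mu)$, the $K$-functional, and
non-negative extensions.

\SECT{2. Clusters and the dual norm.}{2}

To avoid repeated passage to subsequences, we fix a non-principal ultrafilter on
the positive integers and let $\K$ be the corresponding ultrapower of $\R$. Thus
$\K$ is the ordered field of real sequences, two sequences being identified if
they agree on a set from the ultrafilter.

For $a,b\in\K$ we write $a\lesssim b$, or $a=O(b)$, if $|a|\le C|b|$ for some
{\it real} $C$. We write $a\sim b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if
$|a|\le\ve|b|$ for every real $\ve>0$. Put
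$$
\Oc:=\{a\in\K:a\lesssim1\},\qquad \oo:=\{a\in\K:a\ll1\}.
$$
Then $\Oc$ is a valuation ring with maximal ideal $\oo$, and $\Oc/\oo=\R$. The
class $\bar a\in\R$ of $a\in\Oc$ is the limit of the sequence along the
ultrafilter. For a function $c$ with values in $\Oc$ we define $\bar c$
pointwise.

A sequence of moduli defines a function $\omega$ on the non-negative part of $\K$
with the same monotonicity properties. A sequence of measures with $s$ atoms
defines a $\K^d$-valued measure $\nu$ on $\K^n$ with $s$ atoms, and the sequence
of their norms defines $\|\nu\|_*\in\K$. All analytic operations below are
performed termwise.

Let $S\subset\K^n$ be finite, and let $\diam S\ll R$, where $0<R\le1$. A
non-empty set $T\subset S$ is a {\it cluster} if $T=S$ or
$\diam T\ll\dist(T,S\setminus T)$. We put $\rho_T:=\diam T$ and fix a point
$x_T\in T$. If $\#T\ge2$, the equivalence relation $|z-z'|\ll\rho_T$ divides $T$
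into at least two clusters, its {\it children}. Starting from $S$ and passing to
children we obtain every cluster. Hence the clusters form a tree with root $S$
whose leaves are the points of $S$.

For a cluster $T\ne S$ let $T^+$ be its parent, and put $R_T:=\rho_{T^+}$. Then
$R_T\sim\dist(T,S\setminus T)$. We also put $R_S:=R$. For a measure $\nu$ carried
by $S$ let $\nu_T:=\one_T\nu$ and
\begin{equation}\label{BR}
[\nu]_{k,R}:=\max_T\,\max_{|\alpha|\le k}\,R_T^{k-|\alpha|}\,\omega(R_T)\,
\Big|\sum_{z\in T}(z-x_T)^\alpha\nu(z)\Big|.
\end{equation}
By the binomial formula, the inner maximum keeps its order of magnitude if $x_T$
is replaced by any point at distance $O(R_T)$ from $T$.

\begin{lemma}\label{NORM} If $\diam S\ll1$, then $\|\nu\|_*\sim[\nu]_{k,1}$ for
every measure $\nu$ carried by $S$.
\end{lemma}

{\it Proof.} Let $J_xF$ be the Taylor polynomial of $F$ of degree $k$ at $x$.
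Telescoping along the branches of the tree gives
\begin{equation}\label{TEL}
\nu(F)=\nu(J_{x_S}F)+\sum_{T\ne S}\nu_T\big(J_{x_T}F-J_{x_{T^+}}F\big).
\end{equation}
If $\|F\|_{k,\omega}\le1$, then by Taylor's theorem the derivative of order
$\alpha$ at $x_T$ of the polynomial corresponding to $T$ is
$O(R_T^{k-|\alpha|}\omega(R_T))$. Hence $\|\nu\|_*\lesssim[\nu]_{k,1}$.

Conversely, let $\psi\in C_0^\infty(\RN)$ be equal to $1$ near the origin, let
$e_1,\dots,e_d$ be the standard basis of $\R^d$, and put
\begin{equation}\label{BUMP}
F(x):=\psi\Big(\frac{x-x_T}{\kappa R_T}\Big)\,R_T^{k-|\alpha|}\,\omega(R_T)\,
(x-x_T)^\alpha e_l.
\end{equation}
For a small real $\kappa>0$ the first factor equals $\one_T$ on $S$. We have
$D^\beta F=O(R_T^{k-|\beta|}\omega(R_T))$ for $|\beta|\le k+1$. Since
$\omega(R_T)\min\{1,t/R_T\}\le\omega(t)$, it follows that
$\|F\|_{k,\omega}\lesssim1$. Hence $[\nu]_{k,1}\lesssim\|\nu\|_*$.\bx

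\SECT{3. Proof of Theorems \ref{MAIN} and \ref{SEL}: the lower bounds.}{3}

In this section $\omega$ is a fixed modulus. For a measure $\mu$ on $\K^n$ with
at least two atoms, $\sigma(\mu)$ denotes the least distance between its atoms.

\begin{definition}{\em Let $R\in\K$, $0<R\le1$. Let $\mu$ be a measure with
support $S$, $\diam S\ll R$, and put $\tau:=\sigma(\mu)^k\omega(\sigma(\mu))$. We
call $\mu$ {\it $(k,R)$-extremal} if

(a) $|\mu(z)|\sim1$ on $S$, and $\mu$ annihilates the polynomials of degree at
most $k$;

(b) $[\mu]_{k,R}\lesssim\tau$;

(c) whenever $c\in\Oc^S$ and $[c\mu]_{k,R}\lesssim\tau$, the function $\bar c$ is
constant.}
\end{definition}

If (a) holds, then $[\mu]_{k,R}$ does not depend on $R$. By Lemma \ref{NORM},
condition (b) then means that $\|\mu\|_*\lesssim\tau$.

\begin{proposition}\label{EXT} For all $k,n,R$ and every positive $\ve\in\K$
there is a scalar $(k,R)$-extremal measure on $\K^n$ with $N(k,n)$ atoms whose
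support has diameter at most $\ve$.
\end{proposition}

{\it Proof.} We use induction on $n$. For $n=1$ choose a positive
$\sigma\ll\min\{\ve,R\}$ with $\omega(\sigma)\ll\omega(R)$, and put
$\mu(i\sigma):=(-1)^i\binom{k+1}{i}$, $0\le i\le k+1$. Conditions (a) and (b) are
clear. If $c$ is as in (c), then the term $T=S$ of \rf{BR} shows that
$$
\sum_{i=0}^{k+1}\bar c(i\sigma)\,(-1)^i\binom{k+1}{i}\,i^a=0,\qquad 0\le a\le k.
$$
The solutions of this system form a one-dimensional space, so $\bar c$ is
constant.

Now let $n\ge2$, and write $x=(x',x_n)$.\medskip

{\it The first step: the construction.} Put $\sigma_{k+1}:=R$. For
$b=k,k-1,\dots,0$ we successively choose a $(k-b,\sigma_{b+1})$-extremal measure
$\mu_b$ on $\K^{n-1}$ with $N(k-b,n-1)$ atoms. After a translation and a
normalization we may assume that $\mu_b(0)=1$. Put
$$
S_b:=\supp\mu_b,\qquad\sigma_b:=\sigma(\mu_b),\qquad
\tau_b:=\sigma_b^{k-b}\omega(\sigma_b).
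$$
We take the supports so small that $\diam S_k\ll\ve$ and
\begin{equation}\label{SMALL}
\diam S_b\le\tau_{b+1}\sigma_{b+1}^{k+1},\qquad
\omega(\sigma_b)\ll\omega(\sigma_{b+1}),\qquad b<k.
\end{equation}
Let $h_b:=\tau_b/\tau_{b+1}$ for $b<k$, and let $h_k:=0$. By \rf{SMALL},
\begin{equation}\label{HB}
\tau_b\le h_b\ll\sigma_b,\qquad b<k.
\end{equation}

We regard $\mu_b$ as a measure on the hyperplane $x_n=0$ and lift its atom at the
origin to the height $h_b$. Thus we put
$$
\Delta_b:=\delta_{(0,h_b)}-\delta_{(0,0)},\qquad
\tilde\mu_b:=\mu_b+\Delta_b,\qquad \tilde S_b:=\supp\tilde\mu_b.
$$
The required measure is the convolution
$$
\nu:=\tilde\mu_0*\tilde\mu_1*\dots*\tilde\mu_k.
$$
By \rf{SMALL}, all the sums forming $S:=\tilde S_0+\dots+\tilde S_k$ are
distinct. Hence $\nu$ has $\prod_bN(k-b,n-1)=N(k,n)$ atoms, $|\nu|\sim1$ on $S$,
and $\sigma(\nu)\sim\sigma_0$.\medskip

{\it The second step: conditions (a) and (b).} We have
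$$
\nu=\sum_{b=0}^k\Delta_0*\dots*\Delta_{b-1}*\mu_b*
\tilde\mu_{b+1}*\dots*\tilde\mu_k.
$$
Taking differences with steps $h_0,\dots,h_{b-1}$ lowers the degree of a
polynomial by $b$, and maps $C^{k,\omega}$ to $C^{k-b,\omega}$ with norm at most
$h_0\cdots h_{b-1}$. Therefore the $b$-th term annihilates $\Pc_k$, and its norm
is $O(h_0\cdots h_{b-1}\tau_b)=O(\tau_0)$.\medskip

{\it The third step: condition (c).} Let $c\in\Oc^S$ and
$[c\nu]_{k,R}\lesssim\tau_0$. A {\it block of level $b$}, $0\le b\le k+1$, is a
set
$$
T=y+\tilde S_0+\dots+\tilde S_{b-1},\qquad y\in\tilde S_b+\dots+\tilde S_k.
$$
Empty sums of sets are equal to $\{0\}$. We call $y$ the base of $T$ and put
$a_T:=(\tilde\mu_b*\dots*\tilde\mu_k)(y)$, with $a_T:=1$ for $b=k+1$. Thus
$a_T\sim1$. For $b\le k$ and $i+|\alpha|\le k$ define
$$
m_{i,\alpha}(T):=\frac{\tau_b}{\tau_0a_T}\,
(c\nu_T)\big((x_n-y_n)^i(x'-y')^\alpha\big).
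$$
Since $T$ is a cluster with $R_T\gtrsim\sigma_b$, formula \rf{BR} gives
\begin{equation}\label{ROUGH}
m_{i,\alpha}(T)\lesssim\sigma_b^{i+|\alpha|-b}.
\end{equation}

We prove by induction on $b$ that $\bar c$ is constant on every block $T$ of
level $b$ and that, when $b\le k$,
\begin{equation}\label{FINE}
\overline{m_{b,0}(T)}=b!\,\bar c|_T,\qquad
m_{i,\alpha}(T)\lesssim\tau_b\sigma_b^{k+1}\quad\text{if}\quad
i\ge b,\ (i,\alpha)\ne(b,0).
\end{equation}
For $b=0$ we have $T=\{y\}$, and the claim is trivial. For $b=k+1$ it is
condition (c).

Suppose the claim holds at level $b\le k$, and let $T$ be a block of level $b+1$.
We move its base to the origin and write $h=h_b$, $\sigma=\sigma_b$. The block
$T$ is the union of blocks $T_z$, $z\in S_b$, of level $b$. The base of $T_z$ is
$(z,0)$ if $z\ne0$ and $(0,h)$ if $z=0$, and $a_{T_z}=a_T\mu_b(z)$. For $i\ge b$
and $i+|\alpha|\le k$ put
$$
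M_{i,\alpha}(z):=\frac{\tau_b}{\tau_0a_{T_z}}\,
(c\nu_{T_z})\big(x_n^i(x'-z)^\alpha\big).
$$
For $z\ne0$ this is $m_{i,\alpha}(T_z)$. For $z=0$ it equals
$\sum_j\binom ijh^{i-j}m_{j,\alpha}(T_0)$. We estimate the terms with $j<b$ by
\rf{ROUGH} and the other terms by \rf{FINE}. This gives
\begin{equation}\label{LIFT}
M_{i,\alpha}(0)=\one_{\{\alpha=0\}}\binom ib h^{i-b}m_{b,0}(T_0)
+O\big(h^{i-b+1}\sigma^{|\alpha|-1}\big)+O\big(\tau_b\sigma^{k+1}\big).
\end{equation}
Put $c'(z):=M_{b,0}(z)$. By \rf{HB}, \rf{FINE} and \rf{LIFT}, for all $z\in S_b$
we have $c'(z)\in\Oc$,
\begin{equation}\label{CP}
\overline{c'(z)}=b!\,\bar c|_{T_z},\qquad\text{and}\qquad
M_{b,\gamma}(z)\lesssim h\sigma^{|\gamma|-1},\quad 1\le|\gamma|\le k-b.
\end{equation}

Let $G$ be a cluster of $S_b$, where $R_{S_b}:=\sigma_{b+1}$. Then
$\sigma\le R_G\le\sigma_{b+1}$. The union $T_G$ of the blocks $T_z$, $z\in G$, is
a cluster of $S$, and $R_{T_G}\gtrsim R_G$. We apply \rf{BR} to $T_G$ and the
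polynomial $x_n^b(x'-x_G)^\alpha$, $|\alpha|\le k-b$, and obtain
$$
R_G^{k-b-|\alpha|}\omega(R_G)\,\Big|\sum_{z\in G}\mu_b(z)\sum_{\gamma\le\alpha}
\binom{\alpha}{\gamma}(z-x_G)^{\alpha-\gamma}M_{b,\gamma}(z)\Big|\lesssim\tau_b.
$$
Terms with $\gamma\ne0$ occur only if $b<k$. By \rf{CP}, their contribution is at
most a real multiple of
$$
hR_G^{k-b-1}\omega(R_G)\le h\tau_{b+1}=\tau_b.
$$
The terms with $\gamma=0$ therefore show that
$[c'\mu_b]_{k-b,\sigma_{b+1}}\lesssim\tau_b$. Since $\mu_b$ is extremal,
$\overline{c'}$ is constant. By \rf{CP}, $\bar c$ is constant on $T$.

It remains to check \rf{FINE} for $T$ when $b<k$. Let $i\ge b+1$. Applying
\rf{FINE} to the blocks $T_z$ with $z\ne0$, we get
$$
m_{i,\alpha}(T)=h^{-1}\big(M_{i,\alpha}(0)+O(\tau_b\sigma^{k+1})\big).
$$
By \rf{HB} and \rf{LIFT},
$$
m_{b+1,0}(T)=(b+1)\,m_{b,0}(T_0)+O(h/\sigma)+O(\sigma),
$$
and all the other moments with $i\ge b+1$ are $O(\sigma)$. Since
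$\sigma\le\tau_{b+1}\sigma_{b+1}^{k+1}$ by \rf{SMALL}, the induction is
complete.\bx

\begin{corollary}\label{EXTD} For every $d\ge1$ there is a $(k,1)$-extremal
$\K^d$-valued measure on $\K^n$ with $N(k,n)^d$ atoms.
\end{corollary}

{\it Proof.} The case $d=1$ is Proposition \ref{EXT}. Let $\nu'$ be such a
measure for $d-1$, with support $S'$. Let $\mu$ be a scalar
$(k,\sigma(\nu'))$-extremal measure with $N(k,n)$ atoms and support $S\ni0$.
Denote by $\tau'$ and $\tau\le\tau'$ the corresponding numbers from the
definition, and put
$$
\nu(z'+z):=\Big(\mu(z),\ \one_{\{z=0\}}\,\frac{\tau}{\tau'}\,\nu'(z')\Big),
\qquad z'\in S',\ z\in S.
$$
Conditions (a) and (b) are clear. Let $c$ be $\Oc$-valued and let
$\|c\nu\|_*\lesssim\tau$. The first component gives
$[c(z'+\cdot)\mu]_{k,\sigma(\nu')}\lesssim\tau$, so $\bar c$ is constant on every
set $z'+S$. The other components give $\|c\nu'\|_*\lesssim\tau'$, so $\bar c$ is
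constant on $S'$.\bx

{\it Proof of the lower bounds.} For a real measure $\nu$ with support $S$, a set
$S'\subset S$ and $f\in\R^S$, put
$$
\|f\|_{S'}:=\inf\{\|F\|_{k,\omega}:\langle\nu(z),F(z)\rangle=f(z)
\ \text{on}\ S'\}.
$$
These are hyperplane constraints, and for $d=1$ they prescribe the values of $F$.
Suppose that part (ii) of Theorem \ref{MAIN}, or the last statement of Theorem
\ref{SEL}, is false. Then there is a constant $A$ such that
\begin{equation}\label{FALSE}
\|f\|_S\le A\max_{z\in S}\|f\|_{S\setminus\{z\}}
\quad\text{whenever}\quad\#S=N(k,n)^d.
\end{equation}
We have $|\sum_Sf|\le\|\nu\|_*\|f\|_S$. By \rf{FALSE} and the Hahn--Banach
theorem, there are functions $c_z$ on $S$ with
$$
\sum_{z\in S}c_z=1,\qquad c_z(z)=0,\qquad\|c_z\nu\|_*\le A\|\nu\|_*.
$$

We apply this termwise to the measure from Corollary \ref{EXTD}. For some $z$ we
have $\max|c_z|\ge1/\#S$. The function $c:=c_z/\max|c_z|$ belongs to $\Oc^S$ and
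satisfies $\|c\nu\|_*\lesssim\|\nu\|_*$. But $|c|$ takes the values $0$ and $1$,
which contradicts (c).\bx

\SECT{4. Chains of a linear operator.}{4}

Let $u$ be a linear operator on a finite-dimensional real space $Z$. A {\it chain
of length $L\ge0$} is a family $g,ug,\dots,u^{L-1}g$. The space is {\it cyclic}
if it has a basis consisting of one chain. Quotients of a cyclic space by
invariant subspaces are cyclic.

For an arbitrary subspace $W\subset Z$ put
$$
W^{(a)}:=\{g:\ g,ug,\dots,u^ag\in W\},\qquad
\Psi(W):=\prod_{a=1}^\infty
\Big(\frac{(a+1)^2}{a(a+2)}\Big)^{\dim W-\dim W^{(a)}}.
$$
The fractions are greater than $1$, and their product over $a\ge b$ is
$(b+1)/b$. Hence
\begin{equation}\label{ID}
\prod_{a=1}^\infty\Big(\frac{(a+1)^2}{a(a+2)}\Big)^{\min\{a,L\}}=L+1.
\end{equation}
The bases in the next lemma are familiar from the Kronecker--Brunovsk\'y normal
form in linear control theory, see \cite{Br}.

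\begin{lemma}\label{CH} (i). If $W$ contains no non-zero invariant subspace, then
$W$ has a basis consisting of chains whose lengths $L_i$ satisfy
$\prod(L_i+1)=\Psi(W)$.

(ii). Let $L_i\ge0$ be integers. If $\dim W=\sum L_i$ and
$\dim W^{(a)}\ge\sum(L_i-a)_+$ for all $a$, then $\Psi(W)\le\prod(L_i+1)$.

(iii). If $Z$ is spanned by finitely many chains, then some initial segments of
these chains form a basis of $Z$.
\end{lemma}

{\it Proof.} (i). The spaces $W^{(a)}$ decrease to an invariant subspace, that
is, to $\{0\}$. The operator $u$ induces injections
$W^{(a+1)}/W^{(a+2)}\to W^{(a)}/W^{(a+1)}$. We choose vectors representing bases
of these quotients by descending induction on $a$. At stage $a$ we apply $u$ to
the vectors of stage $a+1$, and complete the result by new vectors from
$W^{(a)}$. Each new vector starts a chain of length $a+1$. The chains form a
basis of $W$, and $\dim W-\dim W^{(a)}=\sum\min\{a,L_i\}$. Now apply \rf{ID}.

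(ii). Here $\dim W-\dim W^{(a)}\le\sum\min\{a,L_i\}$, and \rf{ID} applies again.

(iii). Order the vectors $u^bg_i$, $0\le b<L_i$, lexicographically by the pairs
$(b-L_i,i)$. Discard every vector which is a linear combination of its
predecessors. Suppose that $u^bg_i$ is discarded and $b+1<L_i$. No predecessor of
$u^bg_i$ is the last vector of its chain. Applying $u$ to the linear relation, we
see that $u^{b+1}g_i$ is discarded as well.\bx

\begin{lemma}\label{PROD} Let $\varphi\ne0$ be a linear functional on $Z$, and
let $U$ be the largest invariant subspace of $\ker\varphi$. Then $Z/U$ is cyclic.
If $W+U=\ker\varphi$, then
$$
\dim(Z/U)\cdot\Psi(W\cap U)\le\Psi(W).
$$
\end{lemma}

{\it Proof.} Let $q:=\dim Z/U$. The dual of $Z/U$ is spanned by the functionals
$\varphi\circ u^b$, so those with $b<q$ form its basis. An operator is similar to
its transpose, and hence $Z/U$ is cyclic. It also follows that the subspace
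$H:=\ker\varphi/U$ of $Z/U$ satisfies $\dim H^{(a)}=(q-1-a)_+$.

Put $W_0:=W\cap U$. Since $U$ is invariant, $W^{(a)}\cap U=W_0^{(a)}$, and the
quotient map takes $W^{(a)}$ into $H^{(a)}$. Hence
$\dim W^{(a)}\le\dim W_0^{(a)}+\dim H^{(a)}$, with equality for $a=0$. Therefore
$$
\dim W-\dim W^{(a)}\ge\dim W_0-\dim W_0^{(a)}+\min\{a,q-1\},
$$
and the lemma follows from \rf{ID}.\bx

\SECT{5. The upper bound: splitting of measures.}{5}

In this section we prove Theorem \ref{SPLIT}. It suffices to show that if $\nu$
has $s>N(k,n)^d$ atoms, then there is a function $c$ on $\supp\nu$ with
\begin{equation}\label{ONE}
\min c=0,\qquad\max c=1,\qquad\|c\nu\|_*\le C(k,n,d,s)\|\nu\|_*.
\end{equation}
Indeed, both $c\nu$ and $(1-c)\nu$ then have fewer than $s$ atoms, and we can use
induction on $s$.

Suppose that for some $s>N(k,n)^d$ no constant works in \rf{ONE}. A sequence of
counterexamples defines a function $\omega$ and a measure $\nu$ on $\K^n$ with
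support $S$, such that $\#S=s$, $\|\nu\|_*=1$, and
\begin{equation}\label{RIG}
c\in\Oc^S,\quad\|c\nu\|_*\lesssim1\quad\Longrightarrow\quad
\bar c\ \text{is constant}.
\end{equation}
(Otherwise $(c-\min c)/(\max c-\min c)$ would satisfy \rf{ONE} with a real
constant.) We will show that \rf{RIG} implies $s\le N(k,n)^d$.

Multiplication by a translate of a fixed function from $C_0^\infty(\RN)$ is
bounded on $C^{k,\omega}$ uniformly in $\omega$. Hence \rf{RIG} implies that
$\diam S\ll1$. The vectors $(z-z')/|z-z'|$, $z\ne z'$, have finitely many limits
in $\RN$. After a real rotation we may therefore assume that the first
coordinates satisfy
\begin{equation}\label{GEN}
|z_1-z'_1|\sim|z-z'|,\qquad z,z'\in S.
\end{equation}

{\bf 5.1. Lattices of test functions.} For $T\subset S$ we identify $\K^T$ with
the space of functions on $S$ vanishing off $T$, and we put
$c\cdot v:=\sum c(z)v(z)$. A {\it lattice} in $\K^T$ is a finitely generated
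$\Oc$-submodule which spans $\K^T$. A finitely generated torsion-free module over
a valuation ring is free. This gives the following standard facts about a lattice
$Y$.\smallskip

(L1). The real space $\overline Y:=Y/\oo Y$ has dimension $\#T$. Vectors of $Y$
whose classes form a basis of $\overline Y$ form an $\Oc$-basis of $Y$.

(L2). If $\Vc\subset\K^T$ is a $\K$-subspace, then $Y\cap\Vc$ is a direct summand
of $Y$. Hence its image in $\overline Y$ has dimension $\dim_{\K}\Vc$.

(L3). The set $Y^*:=\{c\in\K^T:c\cdot Y\subset\Oc\}$ is a lattice, $Y^{**}=Y$,
and $\overline{Y^*}$ is the dual space of $\overline Y$.\smallskip

Let $\nu_1,\dots,\nu_d\in\K^S$ be the components of $\nu$. For a cluster $T$ and
a positive $r\gtrsim\rho_T$, let $\Pi(T,r)\subset\K^T$ be the $\Oc$-span of the
functions
$$
r^{k-|\alpha|}(x-x_T)^\alpha\,\nu_l\one_T,\qquad|\alpha|\le k,\quad1\le l\le d.
$$
It does not change if $x_T$ is moved by $O(r)$. By Lemma \ref{NORM}, the dual of
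the lattice
$$
\widetilde Y:=\Oc^S+\sum_T\omega(R_T)\,\Pi(T,R_T),\qquad R_S=1,
$$
consists exactly of the functions $c$ in the hypothesis of \rf{RIG}. This dual is
finitely generated. So there is a positive $\eta\ll1$ such that
\begin{equation}\label{OSC}
\max c-\min c\lesssim\eta,\qquad c\in\widetilde Y^*.
\end{equation}

We use the room left by \rf{OSC} to make the weights strictly monotone along the
tree. Choose $\theta\ll1$ such that $\eta\ll\theta^s$ and $\theta\ge\rho_T/R_T$
for all clusters $T$. For clusters with $\#T\ge2$ define $\omega_T$ recursively
by
$$
\omega_T:=\omega_{T^+}\min\{\theta,\ \omega(\rho_T)/\omega(R_T)\},
$$
where $\omega_{S^+}:=\theta$. Every branch of the tree contains at most $s-1$
such clusters, and $\omega(\rho_T)/\omega(R_T)\ge\rho_T/R_T$. Hence
\begin{equation}\label{WT}
\theta^s\omega(\rho_T)\le\omega_T\le\theta\,\omega(\rho_T),\qquad
\omega_T\ll\omega_{T^+},\qquad
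\frac{\omega_{T^+}}{R_T}\le\frac{\omega_T}{\rho_T}.
\end{equation}

We now define $\Oc$-modules $\Lambda_T\subset X_T\subset\K^T$. If $\#T=1$, both
are zero. If $T$ has children $T_j$, we put
$$
\Lambda_T:=\omega_T\,\Pi(T,\rho_T),\qquad
X_T:=\sum_j\big(X_{T_j}+\one_{T_j}\Lambda_T\big).
$$
Thus $X_T$ collects the test functions of all scales up to $\rho_T$. By \rf{WT},
\begin{equation}\label{MON}
\Lambda_{T_j}\subset\oo\,\one_{T_j}\Lambda_T.
\end{equation}

\begin{lemma}\label{MOD} Let $\#T\ge2$. Then $X_T$ contains the functions
\begin{equation}\label{ALL}
\omega_T\rho_T^{k-|\alpha|}(x-x_T)^\alpha\nu_l\one_{T_j}
\end{equation}
for multi-indices $\alpha$ of every order. Furthermore, $tX_T\subset X_T$ for
every affine function $t$ of $x_1$ whose values on $T$ lie in $\Oc$.
\end{lemma}

{\it Proof.} We use induction on $\#T$. The function \rf{ALL} is an
$\Oc$-combination of the functions
$\omega_T\rho_T^{k-|\beta|}(x-x_{T_j})^\beta\nu_l\one_{T_j}$. Those with
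$|\beta|\le k$ lie in $\one_{T_j}\Lambda_T$. Let $|\beta|>k$. If $\#T_j=1$, the
function vanishes. Otherwise \rf{WT} gives
$\omega_T\rho_T^{k-|\beta|}\le\omega_{T_j}\rho_{T_j}^{k-|\beta|}$, so the
function lies in $X_{T_j}$ by the induction hypothesis.

By \rf{GEN}, $t=a+b\,(x-x_T)_1/\rho_T$ with $a,b\in\Oc$. Hence the first
statement gives $t\one_{T_j}\Lambda_T\subset X_T$. Finally,
$tX_{T_j}\subset X_{T_j}$ by the induction hypothesis.\bx

{\bf 5.2. Counting the points of a cluster.} The next proposition is the main
step. The lattice $Y$ in it need not be generated by polynomials, and this
freedom is what allows the induction to close.

\begin{proposition}\label{KEY} Let $T$ be a cluster, let $Y$ be a lattice in
$\K^T$, and let $t$ be a non-constant affine function of $x_1$ whose values on
$T$ lie in $\Oc$. Suppose that\smallskip

(a) $\Oc^T+X_T\subset Y$, \ $\Lambda_T\subset\oo Y$, \ and \ $tY\subset Y$;

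(b) $\bar c$ is constant on $T$ for every $c\in Y^*$;

(c) there is $c_0\in Y^*$ with $\bar c_0=1$ on $T$ and $c_0\cdot X_T\subset\oo$;

(d) the real space $B:=Y/(\oo Y+\Oc^T+X_T)$, with the operator of multiplication
by $t$, is spanned by chains of lengths $L_1,\dots,L_r$.\smallskip

\noindent Then $\#T\le\prod_i(L_i+1)$.
\end{proposition}

{\it Proof.} We use induction on $\#T$. The case $\#T=1$ is trivial, so let $T$
have children $T_j$.\medskip

{\it The first step: an exact annihilator.} By part (iii) of Lemma \ref{CH}, we
may assume that the chains in (d) form a basis of $B$. Lift their first vectors
to $g_i\in Y$, and let $\Vc$ be the $\K$-span of the functions $t^ag_i$,
$0\le a<L_i$. Choose $v_1,\dots,v_p\in\Oc^T+X_T$ whose classes form a basis of
the image of $\Oc^T+X_T$ in $\overline Y$. By (L1), the functions $t^ag_i$
together with $v_1,\dots,v_p$ form a basis of $Y$. In particular,
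$\dim\Vc=\sum L_i$.

Let $M:=Y^*\cap\Vc^\perp$. The map $c\mapsto(c\cdot v_1,\dots,c\cdot v_p)$
identifies $\Vc^\perp$ with $\K^p$ and $M$ with $\Oc^p$. Hence
\begin{equation}\label{MM}
\begin{aligned}
M&=\{c\in\Vc^\perp:\ c\cdot(\Oc^T+X_T)\subset\Oc\},\\
\oo M&=\{c\in\Vc^\perp:\ c\cdot(\Oc^T+X_T)\subset\oo\}.
\end{aligned}
\end{equation}
Replace $c_0$ by the element of $M$ with the same values on $v_1,\dots,v_p$.
Modulo $\oo$ this does not change the values of $c_0$ on $\Oc^T+X_T$. So (c)
still holds, and now $c_0\in M$.\medskip

{\it The second step: passage to the scale $\rho_T$.} Put
$u:=(x-x_T)_1/\rho_T$, regarded as an element of the ring $\Oc^T$, and let
$$
M':=\Oc[u]\,M=\sum_{a<\#T}u^aM.
$$
The function $c_0$ has no zeros on $T$, and $u$ is one-to-one on $T$. Hence $M'$
spans $\K^T$, so it is a lattice. Put
$$
Y':=(M')^*,\qquad Z:=\overline{Y'}.
$$
Then $uY'\subset Y'$, so $u$ acts on $Z$. By Lemma \ref{MOD}, the module
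$\Oc^T+X_T$ is $u$-invariant, and therefore it is contained in $Y'$. By \rf{MM},
$M'\cap\Vc^\perp=M$.

Let $W$ and $Z^\circ$ be the images in $Z$ of $\Vc\cap Y'$ and of $X_T$. By (L2)
and (L3), {\it the annihilator of $W$ in $Z^*=\overline{M'}$ is the image of
$M$}. Let $\varphi\in Z^*$ be the class of $c_0$. By (c), $\varphi$ takes the
value $1$ on the class of the indicator of each point of $T$. We establish four
properties of $W$.\smallskip

(W1). {\it $W$ contains no non-zero $u$-invariant subspace.} Such a subspace is
annihilated by all the sets $u^aM$, and hence by $Z^*$.\smallskip

(W2). {\it $W$ contains the image of $\Lambda_T$.} Indeed, by (a),
$M\cdot\Lambda_T\subset Y^*\cdot\oo Y\subset\oo$.\smallskip

(W3). $W+Z^\circ=\ker\varphi$. The functional $\varphi$ vanishes on $W$ since
$c_0\in M$, and on $Z^\circ$ by (c). Conversely, a functional vanishing on
$W+Z^\circ$ is the class of some $c\in M$ with $c\cdot X_T\subset\oo$. By (b),
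$\bar c$ is a constant $\lambda$. Then $c-\lambda c_0$ maps $\Oc^T+X_T$ into
$\oo$. By \rf{MM} it lies in $\oo M$, so the class of $c$ is
$\lambda\varphi$.\smallskip

(W4). $\Psi(W)\le\prod(L_i+1)$. For $a\ge0$ let $\Vc_a$ be the $\K$-span of the
functions $t^bg_i$, $0\le b<L_i-a$. Since $u$ is an affine function of $t$, we
have $u^b\Vc_a\subset\Vc$ for $b\le a$. Hence the image of $\Vc_a\cap Y'$ lies in
$W^{(a)}$. By (L2), $\dim W^{(a)}\ge\sum(L_i-a)_+$ and $\dim W=\sum L_i$. It
remains to apply part (ii) of Lemma \ref{CH}.\smallskip

Let $U$ be the largest invariant subspace of $\ker\varphi$, and put
$W_0:=W\cap U$. The subspace $Z^\circ$ is invariant, so (W3) shows that
$Z^\circ\subset U$ and
\begin{equation}\label{UW}
U=W_0+Z^\circ,\qquad W+U=\ker\varphi.
\end{equation}
By Lemma \ref{PROD} and (W4), the space $Z/U$ is cyclic and
\begin{equation}\label{TOP}
\dim(Z/U)\cdot\Psi(W_0)\le\prod_i(L_i+1).
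\end{equation}
By (W1) and part (i) of Lemma \ref{CH}, the space $W_0$ has a basis of $u$-chains
whose lengths $L'_i$ satisfy $\prod(L'_i+1)=\Psi(W_0)$.\medskip

{\it The third step: passage to the children.} By \rf{GEN}, the function $\bar u$
is constant on each child and takes different values on different children. So
the polynomials $\prod_{z\in T_j}(\xi-u(z))$ generate pairwise comaximal ideals
of $\Oc[\xi]$. By the Chinese remainder theorem, $\one_{T_j}\in\Oc[u]$.

Consequently $Y'$ is the direct sum of the lattices $Y_j:=\one_{T_j}Y'$, and
$Y_j^*=\one_{T_j}M'$. Let $\pi_j$ be the corresponding projection of $Z$ onto
$Z_j:=\overline{Y_j}$. It is a polynomial in $u$. Hence $U$ is the direct sum of
the spaces $U_j:=\pi_jU$. The spaces $Z_j/U_j$ are cyclic, and their dimensions
$q_j$ satisfy
\begin{equation}\label{QJ}
\sum_jq_j=\dim(Z/U).
\end{equation}

We check the hypotheses of the proposition for $T_j$, $Y_j$ and $u$. We have
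$\Oc^{T_j}+X_{T_j}+\one_{T_j}\Lambda_T\subset Y_j$ and $uY_j\subset Y_j$.
Together with \rf{MON} this gives (a). The lattice $Y_j^*$ is generated by the
functions $\one_{T_j}u^ac$, $c\in M$. Both $\bar u$ and $\bar c$ are constant on
$T_j$, and this gives (b). The function $\one_{T_j}c_0$ satisfies (c).

For (d), let $B_j$ be the quotient of $Z_j$ by the image of $\Oc^{T_j}+X_{T_j}$.
By (W2), the image of $\Lambda_T$ in $Z$ lies in $W\cap Z^\circ\subset W_0$. By
\rf{UW} and the definition of $X_T$, the space $U_j$ is therefore the sum of
$\pi_jW_0$ and the image of $X_{T_j}$. So the image of $U_j$ in $B_j$ is spanned
by chains of lengths $L'_i$.

The quotient of $B_j$ by this image is a quotient of the cyclic space $Z_j/U_j$.
It is a proper quotient, because $\varphi$ vanishes on $U_j$ but not on the image
of $\Oc^{T_j}$. Hence it is spanned by one chain of length $q_j-1$. Thus $B_j$ is
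spanned by chains of lengths $L'_i$ together with one chain of length $q_j-1$.

The induction hypothesis now gives $\#T_j\le q_j\Psi(W_0)$. Summing over $j$ and
using \rf{QJ} and \rf{TOP}, we obtain
$$
\#T\le\dim(Z/U)\cdot\Psi(W_0)\le\prod_i(L_i+1),
$$
as required.\bx

{\bf 5.3. End of the proof of Theorem \ref{SPLIT}.} We apply Proposition
\ref{KEY} with
$$
T:=S,\qquad Y:=\Oc^S+X_S+\theta\,\Pi(S,1),\qquad t:=(x-x_S)_1.
$$
By \rf{WT}, $\omega_S\ll\theta$, so $\Lambda_S\subset\oo Y$. Also
$\theta\le\omega_S/\rho_S$. By Lemma \ref{MOD}, the functions
$\theta(x-x_S)^\alpha\nu_l$ with $|\alpha|=k+1$ therefore lie in $X_S$. Hence
$tY\subset Y$, and (a) holds.

The first inequalities in \rf{WT} give
$\theta^s\widetilde Y\subset Y\subset\widetilde Y$ and
$X_S\subset\theta\widetilde Y$. By \rf{OSC}, every $c\in Y^*$ has oscillation
$O(\eta\theta^{-s})\ll1$, which is (b). Since $\|\nu\|_*=1$, the function $c_0=1$
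lies in $\widetilde Y^*$, and so it satisfies (c).

Finally, write $x-x_S=(t,y)$ with $y\in\K^{n-1}$. The module $\theta\,\Pi(S,1)$
is generated by the chains
$$
t^a\,\theta y^\beta\nu_l,\qquad 0\le a\le k-|\beta|.
$$
There is one such chain for each $l\le d$ and each $\beta\in{\bf Z}_+^{n-1}$ with
$|\beta|\le k$. The proposition gives
$$
s\le\prod_{|\beta|\le k}(k-|\beta|+2)^d=N(k,n)^d.
$$
This contradiction proves \rf{ONE} and Theorem \ref{SPLIT}.\bx

\SECT{6. Proof of Theorems \ref{MAIN} and \ref{SEL}: the upper bounds.}{6}

\begin{lemma}\label{WEAK} Let $\omega$ be a modulus, let $S\subset\RN$ have at
most $s$ points, and let $\Gamma(z)\subset\R^d$, $z\in S$, be closed convex sets.
Suppose that $\Gamma$ has a selection of $C^{k,\omega}$-norm at most $1$ on every
subset of $S$ of at most $N(k,n)^d$ points. Then it has a selection on $S$ of
norm at most $C(k,n,d,s)$.
\end{lemma}

{\it Proof.} Let $C$ be the constant of Theorem \ref{SPLIT}, and let $Q$ be the
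closed ball of radius $C$ in the trace space on $S$. Every element of $Q$ has an
extension of norm at most $2C$. So it suffices to show that the compact convex
set $Q$ meets the closed convex set $\prod_z\Gamma(z)$.

If it does not, there is a measure $\nu$ carried by $S$ such that
$$
\sum_zh(z)>C\|\nu\|_*,\qquad\text{where}\quad
h(z):=\inf\{\langle\nu(z),\xi\rangle:\xi\in\Gamma(z)\}.
$$
Let $c_i$ be the functions from Theorem \ref{SPLIT}, and let $F_i$ be a selection
on $\supp c_i$ of norm at most $1$. Since $c_i\ge0$,
$$
\sum_zh(z)=\sum_i\sum_zc_i(z)h(z)\le\sum_i(c_i\nu)(F_i)\le C\|\nu\|_*,
$$
a contradiction.\bx

We use the following two known results. In each of them $k^\#$ and $C^\#$ depend
only on $k$, $n$ and, in the second, on $d$.

\begin{theorem}\label{FP} (i) {\em (Fefferman \cite{F2}).} Let $\omega$ be a
modulus, $E\subset\RN$, $f:E\to\R$ and $\tau:E\to[0,\infty)$. Suppose that for
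every $S\subset E$ with $\#S\le k^\#$ there is $F_S$ such that
$\|F_S\|_{k,\omega}\le1$ and $|F_S-f|\le\tau$ on $S$. Then there is $F$ such that
$\|F\|_{k,\omega}\le C^\#$ and $|F-f|\le C^\#\tau$ on $E$.

(ii) {\em (Fefferman, Israel and Luli \cite{FIL}).} Let $\Gamma(x)\subset\R^d$,
$x\in E\subset\RN$, be closed convex sets. If $\Gamma$ has a selection of
$C^{k,1}$-norm at most $1$ on every subset of at most $k^\#$ points, then it has
a selection on $E$ of norm at most $C^\#$.
\end{theorem}

For $k=0$ part (i) is elementary: one takes $k^\#=2$ and
$$
F(x):=\min\Big\{1,\ \inf_{y\in E}\big(f(y)+\tau(y)+\omega(|x-y|)\big)\Big\}.
$$

The upper bound in Theorem \ref{SEL} follows from Lemma \ref{WEAK} with $s=k^\#$
and part (ii) of Theorem \ref{FP}.

To prove part (i) of Theorem \ref{MAIN}, we may assume by homogeneity that the
supremum in it is less than $1$. Put $E:=\{w>0\}$ and $\tau:=1/w$ on $E$. The
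intervals $\Gamma(x):=[f(x)-\tau(x),f(x)+\tau(x)]$ have a selection of norm at
most $1$ on every subset of $E$ of at most $N(k,n)$ points. By Lemma \ref{WEAK},
they have a selection of norm at most $C=C(k,n)$ on every subset of at most
$k^\#$ points. Part (i) of Theorem \ref{FP}, applied to $f/C$ and $\tau/C$, gives
$\|f\|_{\Sigma(w)}\le2CC^\#$.

Together with Section 3, this proves Theorems \ref{MAIN} and \ref{SEL}.\bx

\SECT{7. Further results and comments.}{7}

{\bf 7.1. The sum of a Sobolev space and a weighted $L_p$-space.} Let $m\ge1$ and
$n<p<\infty$, and let $L^m_p(\RN)$ be the Sobolev space with the seminorm
$\|\nabla^mF\|_{L_p(\RN)}$. For a non-negative Borel measure $\mu$ let
$\|f\|_\mu$ be the seminorm of $f$ in $L^m_p(\RN)+L_p(\RN;\mu)$. This sum was
studied in \cite{S3} for $m=1$, and by Drake \cite{D} for all $m$. The measures of
Section 3 limit the possible formulas for $\|f\|_\mu$.

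\begin{theorem}\label{SOB} Let $N:=N(m-1,n)$. For every $A\ge1$ there is a
non-negative measure $\mu$ with $N$ atoms such that no family of non-negative
functions $\Phi_i$, each depending on the values of $f$ at fewer than $N$ of the
atoms, satisfies
\begin{equation}\label{FORM}
\|f\|_\mu^p\le\sum_i\Phi_i(f)\le A\|f\|_\mu^p\qquad\text{for all}\ f.
\end{equation}
The same is true for the trace seminorm of $L^m_p(\RN)$ on $\supp\mu$.
\end{theorem}

{\it Proof.} Let $k:=m-1$ and $\omega(t):=t^{1-n/p}$. Denote by $\|\nu\|'$ the
(possibly infinite) norm of a measure as a functional on $L^m_p(\RN)$. The
functions \rf{BUMP} have $L^m_p$-seminorm $O(1)$. Hence
$[\nu]_{k,1}\lesssim\|\nu\|'$ in the setting of Lemma \ref{NORM}. If $\nu$
annihilates $\Pc_k$, the converse inequality follows from \rf{TEL} and Morrey's
inequality.

The argument at the end of Section 3 therefore applies to $L^m_p(\RN)$. It gives
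a set $S$ of $N$ points and a function $f$ on $S$ with two properties. The trace
seminorm of $f$ exceeds $(AN)^{1/p}$. For every $z\in S$ there is a function
$F_z$ of seminorm at most $1$ which agrees with $f$ on $S\setminus\{z\}$.

Let $\mu$ be a multiple of the counting measure on $S$, so large that the
$L_p(\mu)$-norm dominates the trace seminorm. Then $\|\cdot\|_\mu$ coincides with
the trace seminorm. Suppose that \rf{FORM} holds. The terms $\Phi_i$ which do not
involve the point $z$ take the same values at $f$ and at $F_z$, so their sum is
at most $A$. Every term omits some point of $S$. Hence $\|f\|_\mu^p\le AN$, a
contradiction.\bx

For $m=1$ this bound is attained by the double integrals of \cite{S3}. For
$m=n=2$ it is attained, in the case of traces, by the six-point formula of
\cite{S4}. The optimality of six for formulas with linear functionals was proved
by Yang, Yuan and Zhao \cite{YYZ}. We do not prove here that the bound of Theorem
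\ref{SOB} is attained for all $m$ and $n$ when $p<\infty$.\medskip

{\bf 7.2. The $K$-functional.} The $K$-functional of the couple
$(L_\infty(w),\CKO)$ equals $t\|f\|_{\Sigma(w/t)}$. We apply Theorem \ref{MAIN}
and compute the norm on each finite set by duality. This gives
$$
K\big(t;f:(L_\infty(w),\CKO)\big)\sim
\sup_\nu\frac{|\nu(f)|}{\sum_z|\nu(z)|/w(z)+\|\nu\|_*/t},\qquad t>0.
$$
Here $\nu$ runs over the non-zero scalar measures with at most $N(k,n)$ atoms,
all lying in $\{w>0\}$, and the sum is taken over the atoms. The constants of
equivalence depend only on $k$ and $n$.\medskip

{\bf 7.3. Non-negative extensions.} Let $f:E\to[0,\infty)$. Suppose that the
restriction of $f$ to every subset of at most $N(k,n)$ points has a non-negative
extension to $\RN$ of $C^{k,1}$-norm at most $1$. Then $f$ has a non-negative
extension of norm at most $C(k,n)$. This is Theorem \ref{SEL} on the set $\RN$,
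with $\Gamma(x)=\{f(x)\}$ on $E$ and $\Gamma(x)=[0,\infty)$ elsewhere. The number
$N(k,n)$ is sharp here as well, as one sees by adding the constant $1$ to the
functions from part (ii) of Theorem \ref{MAIN}.

\end{document}
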